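\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\s}{\sigma}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}
\title[An explicit zero density estimate with exponent $9/4$]{An explicit zero density estimate with exponent $9/4$ for the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Riemann zeta function has at most $T^{\frac94(1-\s)}(\log T)^{40}$ zeros with real part above $\s$ and ordinate in $(0,T]$, for all $\frac12\le\s\le1$ and $T\ge3$. The exponent $\frac94$ replaces $\frac83$ in the explicit estimate of Kadiri, Lumley and Ng, and $\frac{109}{41}$ in its latest refinement. It is also below the non-explicit exponent $\frac{30}{13}$ of Guth and Maynard, and no factor $T^\varepsilon$ is lost. The main tool is an explicit bound for the number of points at which two Dirichlet polynomials are both large.
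\end{abstract}
\maketitle

\section{Introduction}
For $\frac12\le\s\le1$, write $N(\s,T)$ for the number of zeros $\varrho=\beta+i\gamma$ of $\zeta$, counted with multiplicity, such that $\beta>\s$ and $0<\gamma\le T$. By the computation of Platt and Trudgian \cite{PT}, this number is $0$ for $T\le H_0=3\cdot10^{12}$. We seek an upper bound valid at every height and free of unspecified constants.

Ingham \cite{In37,In40} showed that $N(\s,T)\ll T^{A(1-\s)}(\log T)^5$, first with $A=\frac83$ and then with $A=\frac3{2-\s}$. Huxley \cite{Hux} obtained the uniform exponent $\frac{12}5$, with a larger power of the logarithm. Guth and Maynard \cite{GM} proved
\[
N(\s,T)\ll_\varepsilon T^{\frac{15(1-\s)}{3+5\s}+\varepsilon},
\]
which leads to the uniform exponent $\frac{30}{13}$. Better exponents for $\s>0.76$ are collected in \cite{TTY}.

The explicit estimates that cover most of the strip have stayed with Ingham's methods. Improving on Ramar\'e \cite{Ram}, Kadiri, Lumley and Ng \cite{KLN} computed constants $c_1(\s),c_2(\s)$ for which
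\[
N(\s,T)\le c_1(\s)T^{\frac83(1-\s)}(\log T)^{5-2\s}+c_2(\s)(\log T)^2 .
\]
Chourasiya, Paloj\"arvi and Trudgian \cite{CPT} replaced the right side by an explicit multiple of $T^{\frac{109}{41}(1-\s)}(\log T)^2$. Chourasiya and Simoni\v c \cite[Corollary 1 and Table 1]{CS} made Ingham's second estimate explicit. Their result implies
\begin{equation}\label{CS}
N(\s,T)\le47\,T^{\frac{3(1-\s)}{2-\s}}(\log T)^3\qquad(\tfrac12\le\s\le1,\ T\ge H_0).
\end{equation}
For $\s$ close to $1$ see Bellotti \cite{Bel}. A recent preprint \cite{OAI} gives $N(\frac78,T)=0$; we do not use it.\footnote{A footnote in \cite{CPT} refers to an announced proof of the Riemann Hypothesis. We have not seen it, and nothing here depends on it.}

\begin{thm}\label{main}
For all $\frac12\le\s\le1$ and all $T\ge3$,
\[
N(\s,T)\le T^{\frac94(1-\s)}(\log T)^{40}.
\]
\end{thm}

For example, $N(0.70,T)\le T^{0.675}(\log T)^{40}$, where \cite{KLN} has $T^{0.8}$ and both \cite{CS} and \cite{GM} have $T^{0.692\ldots}$. The power of $T$ is smaller than those of \cite{KLN,CPT,CS} for $\frac23<\s<1$. For $\frac23<\s<\frac{11}{15}$ it is smaller than that of \cite{GM} as well. The preprint \cite{Mix} studies large values of short Dirichlet polynomials through a cubic trace. We have seen only part of it and cannot exclude an overlap at the level of exponents. What we claim is the explicit inequality, with logarithmic loss only.

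The theorem has two limitations. It does not reach the exponent $2$ of the Density Hypothesis. Also, because of the power of $\log T$, it overtakes \eqref{CS} numerically only at great heights. Both points are discussed in Section \ref{tables}.

\section{Setting up the proof}
\subsection{Notation}
Until Section \ref{final} we assume
\begin{equation}\label{standing}
\LL=\log T\ge5000,\qquad \tfrac23\le\s<1,
\end{equation}
so that $T\ge\LL^{587}$. We put
\[
\xi=2\s-1\in[\tfrac13,1),\qquad \RR=T^{\frac98(1-\xi)}=T^{\frac94(1-\s)}.
\]
We write $\ee(y)=e^{2\pi iy}$, and $\|y\|$ for the distance from $y$ to $\mathbb Z$. The $l$-fold divisor function is $d_l$, and $d=d_2$. Norms $\|\cdot\|_2$ of functions on $(0,\infty)$ refer to the measure $dy/y$. The letter $\WW$ denotes a subset of $[T/2,T]$ whose points are at least $1$ apart.

\subsection{The polynomials that detect zeros}
A \emph{block of length} $U$, where $1\le U\le T^{1/2}$, is a polynomial $\sum_{U/2<n\le U}u_nn^{-it}$ with $|u_n|\le1$. Let
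\[
\nu(N)=N^{-1/2}\max(N,T^{1/2})^{-\xi/2}.
\]
A \emph{detector} is a function of one of the following two types.
\begin{itemize}
\item[I.] $\nu(N)\sum_{N/4<n\le N}c_nn^{-it}$, with $|c_n|\le d(n)$ and $1\le N\le T^{9/16}$.
\item[II.] $(UV)^{-\s}\UU(t)\VV(t)$, where $\UU,\VV$ are blocks of lengths $U,V$ and $UV>T^{9/16}$.
\end{itemize}
Thus $\nu(UV)\UU\VV$ is a detector for any two blocks. Mollifying $\zeta$ in the usual way \cite[Chapter 12]{Mon}, we reduce the theorem to counting large values of detectors.

\subsection{How a bilinear form occurs}
The mean value theorem and the Hal\'asz--Montgomery--Huxley estimate \cite{Mon,Hux} settle all but two ranges of lengths. In those ranges two polynomials $A$ and $B$ are large on the same set $\WW$.

By duality, the size of $A$ forces a function $\Phi(y)=\sum_{t\in\WW}c_ty^{-it}$ to concentrate near the integers. The size of $B$ lets us write $\Phi(y)=\sum_k\overline{b_k}\phi(y/k)$ with $\phi$ small. We test the concentration against $\ee(pmy)$ and substitute $y=zkk'$. The product $\phi(y/k)\overline{\phi(y/k')}$ becomes $\phi(zk')\overline{\phi(zk)}$, and for fixed $z$ we obtain a bilinear form with kernel $\ee(z\cdot mk\cdot pk')$. We bound it by Vinogradov's method for type II sums.

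Fourier expansion of the Hal\'asz--Montgomery sum is also the starting point of \cite{GM}. The extra variable $p$ is in the spirit of the amplifications in \cite{HB} and \cite{DFI}. To avoid a loss of $T^\varepsilon$, we treat separately the part of $\phi$ near rationals of small denominator.

\section{Preliminary lemmas}
\subsection{Facts about the Riemann zeta function}
\begin{lem}\label{zeta}
\textup{(i)} For $t\in[T/2,T]$, at most $\LL$ zeros satisfy $|\gamma-t|<1$.

\textup{(ii)} Let $s=\beta+it$ with $\frac12\le\beta\le1$ and $t\ge2\pi$, and put $x=\sqrt{t/2\pi}$. There is a number $\widetilde\chi(s)$ of modulus $x^{1-2\beta}$ such that
\[
\Big|\zeta(s)-\sum_{n\le x}n^{-s}-\widetilde\chi(s)\sum_{n\le x}n^{s-1}\Big|\le5x^{-\beta}.
\]
\end{lem}
\begin{proof}
For $t\ge e$, the number of zeros up to height $t$ differs from $\frac t{2\pi}\log\frac t{2\pi e}+\frac78$ by at most $0.11\log t+0.29\log\log t+2.29+\frac1{5t}$. This is due to Platt and Trudgian (see \cite[(1)]{Sim}) and gives (i). Part (ii) is \cite[Corollary 1 and Table 1]{Sim}.
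\end{proof}

\subsection{Bounds for divisor sums}
We use the elementary inequalities
\begin{equation}\label{elem}
\begin{gathered}
d_l(mn)\le d_l(m)d_l(n),\qquad d_l(n)d_{l'}(n)\le d_{ll'}(n),\\
\sum_{n\le x}d_l(n)\le x(1+\log x)^{l-1}\quad(x\ge1).
\end{gathered}
\end{equation}

\begin{lem}\label{div}
\textup{(i)} Let $\sum a_nn^{-it}$ be a product of $j$ blocks whose lengths have product $N$. Then $\sum|a_n|^2\le N(0.51\LL)^{j(j-1)}$.

\textup{(ii)} For $D>1$, we have $\sum_{r\le D}d_l(r)/r\le(e+e\,l^{-1}\log D)^l$.

\textup{(iii)} For $n\le T^{3/4}$, we have $d(n)\le T^{0.098}$.

\textup{(iv)} For every positive integer $s$, we have $\sum_{g\mid s}d(g)g^{-1/2}\le e^{60}s^{1/160}$.

\textup{(v)} Let $D,\kappa\ge1$. Every positive integer $n\le D^\kappa$ has a divisor $r\le D$ with $d(n)\le(2d(r))^\kappa$.
\end{lem}
\begin{proof}
(i) Let $r(n)\le d_j(n)$ count the factorizations $n=n_1\cdots n_j$ with $n_i$ at most the length $U_i$ of the $i$th block. Then $\sum|a_n|^2\le\sum r(n)d_j(n)\le\prod_i\sum_{n\le U_i}d_j(n)$. Now apply \eqref{elem}.

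(ii) The sum is at most $D^\epsilon\zeta(1+\epsilon)^l\le D^\epsilon(1+1/\epsilon)^l$. Take $\epsilon=l/\log D$.

(iii) Nicolas and Robin \cite{NR} proved $\log d(n)\le1.07\log n/\log\log n$ for $n\ge3$. The right side increases for $n\ge16$, and $1.07\cdot0.75/\log3750<0.098$.

(iv) The sum is at most $\prod_{p\mid s}(1-p^{-1/2})^{-2}\le\exp\sum_{p\mid s}2/(\sqrt p-1)$. For $p>2000$ we have $2/(\sqrt p-1)\le(\log p)/160$. The primes below $100$, the $53$ primes in $(100,400)$ and the $225$ primes in $(400,2000)$ give
\[
\sum_{p<2000}\frac1{\sqrt p-1}<11+\frac{53}9+\frac{225}{19}<30.
\]

(v) This is an inequality of the van der Corput--Landreau kind \cite{Lan}. We may assume $n>D$. Give each prime power $p^i\mid n$, $i\ge1$, the weight $\log p$ and the value $\log(1+1/i)$. Order these prime powers by decreasing ratio of value to weight. Each initial segment consists of the prime powers dividing some divisor $r$ of $n$, and it has weight $\log r$ and value $\log d(r)$. The first such divisor $r'>D$ carries at least $1/\kappa$ of the total weight, hence at least $1/\kappa$ of the total value. Its predecessor $r$ satisfies $r\le D$ and $d(r')\le2d(r)$.
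\end{proof}

\subsection{Mean value inequalities}
If the reals $t$ in a finite set are at least $1$ apart, then by \cite[Corollary 2]{MV}
\begin{equation}\label{MV}
\int_{y_1}^{y_2}\Big|\sum_tc_ty^{-it}\Big|^2\frac{dy}y\le\Big(\log\frac{y_2}{y_1}+2\pi\Big)\sum_t|c_t|^2 .
\end{equation}
The next lemma is duality combined with Gallagher's smoothing \cite{Gal}.

\begin{lem}\label{local}
Let $A(t)=\sum_{N'<n\le N}a_nn^{-it}$ with $\sum|a_n|^2\le G$, where $G>0$ and $N\ge1$, and let $T_0\ge2N$. Suppose that $|A(t)|^2\ge hG$ at $R$ points of $[-T_0,T_0]$. Then there is a function $\Phi(y)=\sum_tc_ty^{-it}$, summed over these points and with $|c_t|=1$, such that
\[
R^2h\le T_0\int_E|\Phi(y)|^2\frac{dy}y,\qquad E=\bigcup_{N'<n\le N}[ne^{-1/T_0},ne^{1/T_0}].
\]
Every $y\in E$ satisfies $\|y\|\le2N/T_0$.
\end{lem}
\begin{proof}
The intervals are disjoint. Let $f$ equal $a_n$ on the $n$th interval and $0$ elsewhere. Then $\|f\|_2^2\le2G/T_0$ and
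\[
\int f(y)y^{-it}\frac{dy}y=\frac{2\sin(t/T_0)}t\,A(t),\qquad \frac{2\sin(t/T_0)}t\ge\frac{\sqrt2}{T_0}\quad(|t|\le T_0).
\]
Choose $c_t=|A(t)|/A(t)$ and apply Cauchy's inequality to $\int f\Phi\,dy/y$. The last claim follows from $e^{1/T_0}-1\le2/T_0$.
\end{proof}

\begin{lem}\label{sieve}
For $L\ge1$ and real $z$, let $\NN_L(z)$ count the integers $|l|\le L$ with $\|zl\|\le1/(2L)$. Then
\[
\Big|\sum_{1\le l,l'\le L}\alpha_l\alpha'_{l'}\ee(zll')\Big|^2\le5L\,\NN_L(z)\sum|\alpha_l|^2\sum|\alpha'_{l'}|^2 .
\]
\end{lem}
\begin{proof}
Apply Cauchy's inequality in $l'$. Put $S(u)=(\sin\pi u/\pi u)^2$ and majorize the range of $l'$ by $\frac{\pi^2}4S(l'/2L)$. Poisson summation gives
\[
\sum_{l'\in\mathbb Z}S(l'/2L)\ee(\theta l')=2L\max(0,1-2L\|\theta\|).
\]
Expand the square and use $2|\alpha_{l_1}\alpha_{l_2}|\le|\alpha_{l_1}|^2+|\alpha_{l_2}|^2$ and $\pi^2/2<5$.
\end{proof}

\subsection{Choice of the weights}
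For an integer $M\ge1$, Fej\'er's kernel $F_M(y)=\sum_{|m|<M}(1-|m|/M)\ee(my)$ is non-negative, and
\begin{equation}\label{fejer}
F_M(y)\ge4M/\pi^2\qquad\text{when }\|y\|\le1/(2M).
\end{equation}
Given $N$, we put $w(y)=\max(0,1-\frac14|\log(y/N)|)$. The triangle function has a non-negative Fourier transform, so
\begin{equation}\label{w}
w(y)=\int_{\mathbb R}(y/N)^{i\tau}\,d\varpi(\tau)
\end{equation}
for a probability measure $\varpi$.

\section{Proof of the Main Theorem}
\subsection{Detecting the zeros}
\begin{lem}\label{detect}
There are a family of detectors $D_\omega$ and a positive measure $d\omega$ of total mass at most $15\LL^2$, depending only on $\s$ and $T$, such that
\[
\int|D_\omega(\gamma)|\,d\omega\ge0.99
\]
for every zero with $\beta>\s$ and $T/2<\gamma\le T$.
\end{lem}
\begin{proof}
Let $X=T^{1/2}/4$, so that $x=\sqrt{\gamma/2\pi}$ lies in $(X,2X)$. Multiply the formula of Lemma \ref{zeta}(ii) by $\sum_{m\le X}\mu(m)m^{-\varrho}$, which has modulus at most $3X^{1/3}$. This gives
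\begin{equation}\label{moll}
\Big|\sum_{m\le X}\sum_{n\le x}\frac{\mu(m)}{(mn)^\varrho}+\widetilde\chi(\varrho)\sum_{m\le X}\sum_{n\le x}\frac{\mu(m)}{m^\varrho n^{1-\varrho}}\Big|\le15X^{-1/3}<0.01 .
\end{equation}
Cut both sums into boxes $U/2<m\le U$, $V/2<n\le V$. Here $U$ runs over the numbers $2^{-j}X\ge1$ with $j\ge0$, of which there are at most $0.73\LL$. The variable $V$ takes the same values and also the value $2X$.

In the first sum, the boxes with $V\le X$ and $UV\le T^{1/2}$ contain all pairs with $mn\le X$. Together they therefore contribute
\begin{equation}\label{short}
1+\sum_{X<n\le4X}c_nn^{-\varrho},\qquad|c_n|\le d(n),
\end{equation}
with $c_n$ independent of $\varrho$. Every other box of the first sum has $UV\ge T^{1/2}/2$, and from it we take out the factor $(UV)^{-\beta}\le\sqrt2\,\nu(UV)$. From a box of the second sum we take out
\[
x^{1-2\beta}U^{-\beta}V^{\beta-1}=(UV)^{-1/2}(Ux^2/V)^{\frac12-\beta}\le\sqrt{2\pi}\,\nu(UV).
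\]
The inequality holds because $Ux^2/V\ge UT^{1/2}/2\pi\ge\max(UV,T^{1/2})/2\pi>1$.

The remaining coefficients still depend on $\beta$ and $x$. To remove $\beta$, write
\[
\Big(\frac Um\Big)^\beta=\sum_{j\ge0}\frac{(\beta\log2)^j}{j!}\Big(\frac{\log(U/m)}{\log2}\Big)^j ,
\]
apply the triangle inequality, and replace $\beta$ by $1$. The weights $(\log2)^j/j!$ have sum $2$. Treat $(V/n)^\beta$ and $(V/n)^{1-\beta}$ likewise. With $\log4$ in place of $\log2$, the same expansion bounds the sum in \eqref{short} by detectors of type I with total weight $4$.

The condition $n\le x$ matters only for $V=2X$. There we use
\[
1_{n\le x}=\int_0^1\ee(n\theta)\sum_{1\le l\le x}\ee(-l\theta)\,d\theta .
\]
The inner sum has modulus at most $\min(T^{1/2},1/(2\|\theta\|))$, whose integral is $1+\LL/2$. In view of \eqref{moll} and \eqref{short}, the lemma holds with total mass at most
\[
4+4(\sqrt2+\sqrt{2\pi})(0.73\LL)(0.73\LL+1+\LL/2)\le15\LL^2.\qedhere
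\]
\end{proof}

\subsection{Large values of one polynomial}
The following is an explicit form of the mean value estimate and of Huxley's estimate \cite{Hux}.

\begin{lem}\label{one}
Let $N\ge1$ and $A(t)=\sum_{N/32<n\le N}a_nn^{-it}$ with $\sum|a_n|^2\le G$. If $|A(t)|^2\ge hG>0$ on $\WW$, then
\[
|\WW|\le\frac{204N}h+13\min\Big(\frac Th,\ \frac{3\cdot10^6\,TN}{h^3}\Big).
\]
\end{lem}
\begin{proof}
Let $M=1+\lfloor h^2/(1660^2N)\rfloor$ and $T_0=4MN$. Cover $[T/2,T]$ by at most $1+T/(16MN)$ intervals of length $2T_0$, and suppose that one of them contains $R\ge1$ points of $\WW$. After a translation in $t$, Lemma \ref{local} applies. We have $E\subset J=[Ne^{-1/4}/32,Ne^{1/4}]$, so \eqref{fejer} gives
\[
R^2h\le\pi^2N\int_JF_M(y)|\Phi(y)|^2\frac{dy}y .
\]
By \eqref{MV}, the constant term of $F_M$ contributes at most $10.3R$ to the integral. For $m\ne0$ and real $u$, the second derivative test \cite[Lemma 4.4]{Tit} in the variable $\log y$ gives
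\[
\Big|\int_Jy^{iu}\ee(my)\frac{dy}y\Big|\le8\Big(\frac{2\pi|m|N}{42}\Big)^{-1/2}\le\frac{21}{\sqrt{|m|N}} .
\]
Hence $Rh\le102N+830R\sqrt{(M-1)N}\le102N+Rh/2$, so $R\le204N/h$. Summing over the intervals gives $|\WW|\le204N/h+13T/(Mh)$, and the lemma follows.
\end{proof}

\subsection{Two counting lemmas}
In this subsection and the next, $N$, $K$ and the positive integer $\kappa\le7$ satisfy
\begin{equation}\label{NK}
T^{\frac34}\le N\le T^{\frac9{10}},\qquad T^{\frac9{32}}\le K\le T^{\frac9{20}},\qquad(K/2)^{\kappa/2}\ge60(NT)^{1/2}.
\end{equation}
The variables $k,k'$ run over the integers in $(K/2,K]$. We put
\[
Q=\Big\lfloor\frac12\sqrt{\frac TN}\Big\rfloor,\qquad Y=T^{1/80},\qquad\II=\Big[\frac{N}{e^4K},\frac{2e^4N}K\Big],
\]
\[
\Theta=\Big(e+\frac{e\log K}{2^{\kappa+1}}\Big)^{2^{\kappa-1}}.
\]
For $x\in\II$ define a norm on $\mathbb R^2$ by
\[
|(l,n)|_x=\max\Big(\frac{|l|}{QK},\ 2Q|xl-n|\Big).
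\]
Its unit ball has area $2K$. Let $\lambda=\lambda(x)$ be the least norm of a non-zero integer vector. By Minkowski's theorem, $\lambda\le(2/K)^{1/2}$. Since $x>1$, every non-zero integer vector in the unit ball has $ln>0$, and it also has $|n|\le60(NT)^{1/2}$.

Let $(q,s)$ be the integer vector of norm $\lambda$ with the least positive $q$. Then $q$ and $s$ are coprime positive integers. We call $x$ \emph{major} if $\lambda(x)<Y/K$, and \emph{minor} otherwise.

\begin{lem}\label{major}
If $\psi$ is supported on the major points and $|b_k|\le1$, then
\[
\int_0^\infty\Big|\sum_kb_k\psi(y/k)\Big|^2\frac{dy}y\le T^{1/8}K\|\psi\|_2^2 .
\]
\end{lem}
\begin{proof}
Fix $y$, and consider a $k$ for which $x=y/k$ is major, with vector $(q,s)$. Write $g=\gcd(q,k)$, $q=gq_0$, $k=gk_0$ and $s_0=sk_0$. The vector $(q_0,s_0)$ is primitive, and
\[
0<q_0\le QY,\qquad|q_0y-s_0|=k_0|qx-s|\le Y/(2Q).
\]
These inequalities define a parallelogram of area $Y^2$. Order its primitive vectors by slope. Consecutive ones span with the origin non-overlapping triangles of area at least $\frac12$, so there are at most $2Y^2+1\le3Y^2$ of them.

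Given $(q_0,s_0)$, there are at most $d(s_0)$ choices of $k_0$. Then $g$ lies in $(K/2k_0,K/k_0]$, and over this range $\sum1/g\le1$. Hence $\sum_k1/(g\,d(s_0))\le3Y^2$, and Cauchy's inequality gives
\[
\Big|\sum_kb_k\psi(y/k)\Big|^2\le3Y^2\sum_kg\,d(s)d(k_0)|\psi(y/k)|^2 .
\]
Integrate, and substitute $y=kx$ in each term. For a fixed major $x$,
\[
\sum_kg\,d(s)d(k_0)\le d(s)\sum_{g\mid q}g\sum_{k_0\le K/g}d(k_0)\le d(sq)K\LL .
\]
Finally, $sq\le2xq^2\le e^4TY^2/K\le T^{3/4}$. By Lemma \ref{div}(iii),
\[
3Y^2\LL\,d(sq)\le3\LL T^{0.123}\le T^{1/8}.\qedhere
\]
\end{proof}

\begin{lem}\label{minor}
If $x$ is minor, then
\[
\sum_kd(k)\,\NN_{QK}(x/k)^{1/2}\le K\Sigma,\qquad\Sigma=(1+2e^{60})\LL+28\LL^{3/2}\Theta .
\]
\end{lem}
\begin{proof}
The number $\NN_{QK}(x/k)$ is at most the number of integer vectors $(l,n)$ in the unit ball with $k\mid n$. Among these, the multiples of $(q,s)$ number at most
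\[
1+\frac{2\gcd(k,s)}{k\lambda}\le1+\frac{4\gcd(k,s)}Y .
\]
We have $s\le T=Y^{80}$, so Lemma \ref{div}(iv) gives
\[
\sum_kd(k)\Big(1+\frac{4\gcd(k,s)}Y\Big)^{1/2}\le K\LL\Big(1+\frac2{Y^{1/2}}\sum_{g\mid s}\frac{d(g)}{g^{1/2}}\Big)\le(1+2e^{60})K\LL .
\]

Let $\mathcal S$ be the set of integer vectors in the unit ball that are not multiples of $(q,s)$, and let $\NN'(k)$ count those with $k\mid n$. Complete $(q,s)$ to a basis of $\mathbb Z^2$ by $(q',s')$, and write $(l,n)=i(q,s)+j(q',s')$. On $\mathcal S$,
\[
0<|j|=|q(n-xl)-l(s-xq)|\le\lambda K,
\]
and for each $j$ the integer $i$ lies in an interval of length $2/\lambda$.

Let $r\le D=(K/2)^{1/2}$, so that $r\lambda\le1$, and put $g=\gcd(r,s)$. Since $\gcd(s,s')=1$, the condition $r\mid n$ forces $g\mid j$. It then fixes $i$ modulo $r/g$. So the number of vectors of $\mathcal S$ with $r\mid n$ is at most
\[
\frac{2\lambda K}g\Big(\frac{2g}{r\lambda}+1\Big)\le\frac{6K}r .
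\]
On $\mathcal S$ we have $0<|n|\le D^\kappa$ by \eqref{NK}. Parts (v) and (ii) of Lemma \ref{div}, with $d(r)^\kappa\le d_{2^\kappa}(r)$, now give
\[
\sum_k\NN'(k)\le\sum_{(l,n)\in\mathcal S}d(|n|)\le2^\kappa\sum_{r\le D}d(r)^\kappa\,\frac{6K}r\le768K\Theta^2 .
\]
As $\sum_kd(k)^2\le K\LL^3$, Cauchy's inequality bounds $\sum_kd(k)\NN'(k)^{1/2}$ by $28K\LL^{3/2}\Theta$.
\end{proof}

\subsection{Large values of two polynomials}
\begin{prop}\label{two}
Assume \eqref{NK}. Let $A(t)=\sum_{N/8<n\le N}a_nn^{-it}$ with $\sum|a_n|^2\le G$, and let $B(t)=\sum_kb_kk^{-it}$ be a block of length $K$. If $|A(t)|^2\ge hG>0$ and $|B(t)|^2\ge h'K>0$ on $\WW$, then
\[
|\WW|\le\frac{735(NT)^{1/2}}h+\frac{45T^{9/8}+(\LL^{10}+\LL^4\Theta)\,T^{3/4}N^{1/4}K^{1/2}}{hh'} .
\]
\end{prop}
\begin{proof}
Let $R=|\WW|\ge1$, and take $\Phi$ and $E$ from Lemma \ref{local} with $T_0=T$. Define
\[
\phi(x)=\sum_{t\in\WW}\frac{c_t}{\overline{B(t)}}\,x^{-it},\qquad\text{so that}\qquad\Phi(y)=\sum_k\overline{b_k}\,\phi(y/k).
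\]
Let $\phi_1$ and $\phi_2$ be the restrictions of $\phi$ to the minor and the major points of $\II$, extended by zero. Put $\Phi_i(y)=\sum_k\overline{b_k}\phi_i(y/k)$. Then $\Phi=\Phi_1+\Phi_2$ on the support of $w$. By \eqref{MV} and Lemma \ref{major},
\begin{equation}\label{norms}
\int w|\Phi|^2\frac{dy}y\le15R,\qquad\|\phi_i\|_2^2\le\frac{15R}{h'K},\qquad\|\Phi_2\|_2^2\le\frac{15T^{1/8}R}{h'} .
\end{equation}

Let $y\in E$. Then $w(y)\ge0.48$, and $\|py\|\le2NQ/T\le1/(2Q)$ for every integer $1\le p\le Q$. So $w(y)\sum_{p=1}^QF_Q(py)\ge Q^2/6$ by \eqref{fejer}. Expanding $F_Q$, we obtain
\[
\int_E|\Phi|^2\frac{dy}y\le2\|\Phi_2\|_2^2+\frac{12}{Q^2}\Big(Q\int w|\Phi_1|^2\frac{dy}y+2|\mathcal O|\Big),
\]
where
\[
\mathcal O=\sum_{p,m=1}^Q\Big(1-\frac mQ\Big)\int w(y)|\Phi_1(y)|^2\ee(pmy)\frac{dy}y .
\]
Since $\int w|\Phi_1|^2dy/y\le30R+2\|\Phi_2\|_2^2$ and $Q\ge24$, Lemma \ref{local} and \eqref{norms} give
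\begin{equation}\label{reduce}
\frac{R^2h}T\le\frac{360R}Q+\frac{45T^{1/8}R}{h'}+\frac{24|\mathcal O|}{Q^2}.
\end{equation}

Now expand $|\Phi_1(y)|^2=\sum_{k,k'}\overline{b_k}b_{k'}\phi_1(y/k)\overline{\phi_1(y/k')}$. Substitute $y=zkk'$ in each term, and insert \eqref{w}. This yields
\[
\mathcal O=\iint(z/N)^{i\tau}\sum_{1\le l,l'\le QK}\alpha_l\alpha'_{l'}\ee(zll')\,\frac{dz}z\,d\varpi(\tau),
\]
with
\[
\alpha_l=\sum_{\substack{mk=l\\ m\le Q}}\Big(1-\frac mQ\Big)\overline{b_k\phi_1(zk)}\,k^{i\tau},\qquad
\alpha'_{l'}=\sum_{\substack{pk'=l'\\ p\le Q}}b_{k'}\phi_1(zk')\,k'^{\,i\tau}.
\]
By Cauchy's inequality, each of $\sum|\alpha_l|^2$ and $\sum|\alpha'_{l'}|^2$ is at most
\[
\sum_{m\le Q}\sum_kd(mk)|\phi_1(zk)|^2\le Q\LL\sum_kd(k)|\phi_1(zk)|^2 .
\]
Apply Lemma \ref{sieve} with $L=QK$ and substitute $x=zk$. Then Lemma \ref{minor} and \eqref{norms} give
\begin{align*}
|\mathcal O|&\le Q\LL(5QK)^{1/2}\int|\phi_1(x)|^2\sum_kd(k)\NN_{QK}(x/k)^{1/2}\frac{dx}x\\
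&\le15\sqrt5\,\LL\,\Sigma\,Q^{3/2}K^{1/2}R/h' .
\end{align*}
Insert this in \eqref{reduce}, and use $Q\ge0.49(T/N)^{1/2}$. The stated bound follows with $1200\LL\Sigma$ in place of $\LL^{10}+\LL^4\Theta$. The former quantity is the smaller, since $\LL\ge5000$.
\end{proof}

\subsection{Large values of detectors}
\begin{prop}\label{large}
Let $D$ be a detector, and let $v\ge v_0=1/(20\LL^2)$. If $|D(t)|\ge v$ on $\WW$, then $|\WW|\le(v_0/v)^2\LL^{36}\RR$.
\end{prop}
\begin{proof}
Every bound for $|\WW|$ obtained below is a sum of terms $cv^{-j}$, with $j\ge2$ and $c$ independent of $v$. So it suffices to check that its value at $v=v_0$ is at most $\LL^{36}\RR$. The numerical estimates are made at that value.

\emph{Type I.} Apply Lemma \ref{one} to $(D/\nu(N))^2$, whose coefficients are bounded by $d_4(n)$. By \eqref{elem} we may take $G=6N^2\LL^{15}$ and $h=v^4\max(N^2,T)^\xi/(6\LL^{15})$. Since $N^2\le T^{9/8}$, we get $|\WW|\le1302v^{-4}\LL^{15}\RR$, which suffices.

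\emph{Type II.} Split $\WW$ in two according to which of $U^{-\s}|\UU|$ and $V^{-\s}|\VV|$ is larger. By symmetry it is enough to prove the bound $2\LL^{35}\RR$ when $U^{-\s}|\UU|\ge v^{1/2}$ throughout $\WW$. Write $U=T^u$ and $V=T^{u'}$.

For $2\le j\le5$, let $A$ be $\UU^j$ or $\UU^{j-1}\VV$, and let $N=T^\theta$ be the product of the lengths of its factors. Then $|A|^2\ge v^jN^{1+\xi}$ on $\WW$. By Lemma \ref{div}(i) we may take
\[
h=N^\xi/\Gamma_j,\qquad\Gamma_j=v^{-j}(0.51\LL)^{j(j-1)}.
\]
At $v=v_0$ we have $\Gamma_2\le105\LL^6$ and $\Gamma_3\le141\LL^{12}$, and $\Gamma_j\le5\LL^{30}$ in all four cases. Lemma \ref{one} gives
\begin{equation}\label{basic}
|\WW|\le204\Gamma_jT^{\theta(1-\xi)}+\min\big(13\Gamma_jT^{1-\theta\xi},\ 4\cdot10^7\,\Gamma_j^3T^{1+\theta(1-3\xi)}\big).
\end{equation}

Suppose that $\frac9{10}\le\theta\le\frac98$. If $\xi\le\frac59$, then $1-\theta\xi\le\frac98(1-\xi)$. If $\xi\ge\frac59$, then $1+\theta(1-3\xi)\le\frac98(1-\xi)-\frac1{10}$. As $T^{1/10}\ge\LL^{58}$, in both cases
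\begin{equation}\label{good}
|\WW|\le\big(217\Gamma_j+4\cdot10^7\,\Gamma_j^3T^{-1/10}\big)\RR\le\LL^{35}\RR .
\end{equation}
The following four cases cover all possibilities.

\emph{Case 1: $u$ lies in $[\frac9{40},\frac9{32}]$, $[\frac3{10},\frac38]$ or $[\frac9{20},\frac12]$.} Then \eqref{good} applies to $\UU^4$, $\UU^3$ or $\UU^2$ respectively.

\emph{Case 2: $u<\frac9{40}$ and $u'+4u\ge\frac9{10}$.} Let $i$ be the least integer with $u'+iu\ge\frac9{10}$. Then $1\le i\le4$ and $u'+iu\le\frac98$, so \eqref{good} applies to $\UU^i\VV$.

\emph{Case 3: $u'+4u<\frac9{10}$.} Consider first the points at which $|\VV|^2/V\ge vT^{(9\xi-1)/16}$. Lemma \ref{one}, applied to $\VV^2$ with $h=T^{(9\xi-1)/8}/\Gamma_2$, shows that there are at most $217\Gamma_2\RR$ of them.

On all of $\WW$ we have $|\UU\VV|^2/(UV)\ge v^2T^{9\xi/16}$. Hence $|\UU|^2/U\ge vT^{1/16}$ at the other points. There, for $A=\UU^4\VV$, we have $N<T^{9/10}$ and may take
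\[
h=\max\big(N^\xi,\ T^{(9\xi+3)/16}\big)/\Gamma_5 .
\]
Moreover,
\begin{align*}
1-\tfrac{9\xi+3}{16}&\le\tfrac98(1-\xi)&&(\xi\le\tfrac59),\\
\tfrac{19}{10}-\tfrac{3(9\xi+3)}{16}&\le\tfrac98(1-\xi)-\tfrac1{10}&&(\xi\ge\tfrac59).
\end{align*}
So Lemma \ref{one} gives the bound \eqref{good} for the number of these points.

\emph{Case 4: $\frac38<u<\frac9{20}$ or $\frac9{32}<u<\frac3{10}$.} Take $A=\UU^j$, with $j=2$ in the first range and $j=3$ in the second. Then $\frac34\le\theta\le\frac9{10}$, and $\theta\ge\frac{27}{32}$ when $j=3$.

If $\xi\ge\frac59$, then $1+\theta(1-3\xi)\le\frac98(1-\xi)-\frac23(\theta-\frac34)$. The minimum in \eqref{basic} is therefore at most $4\cdot10^7\,\Gamma_2^3\RR$ for $j=2$, and at most $4\cdot10^7\,\Gamma_3^3T^{-1/16}\RR$ for $j=3$. In both cases $|\WW|\le\LL^{23}\RR$.

Now let $\xi\le\frac59$. We apply Proposition \ref{two} with
\[
B=\UU,\qquad K=U,\qquad h'=vK^\xi,\qquad\kappa=2j+1.
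\]
The last condition in \eqref{NK} holds because $NK=K^{j+1}\ge T^{9/8}$. We compare each of the three terms with $\RR$.

First, $\frac{1+\theta}2-\theta\xi\le\frac98(1-\xi)$ for $(\theta,\xi)\in[\frac34,\frac9{10}]\times[\frac13,\frac59]$, as one checks at the four corners. Second, $T^{9/8}(NK)^{-\xi}\le\RR$. Third, since $\xi\ge\frac13$,
\[
\frac{T^{3/4}N^{1/4}K^{1/2}}{(NK)^\xi}=
\begin{cases}
T^{\frac34+u(1-3\xi)}\le\RR&(j=2),\\
T^{\frac34+u(\frac54-4\xi)}\le\RR\,T^{-3/128}&(j=3).
\end{cases}
\]
For $j=2$ we have $\Theta\le(\LL/50)^{16}$. For $j=3$ we have $\Theta\le(\LL/250)^{64}\le\LL^9T^{3/128}$; indeed $64\log(\LL/250)-3\LL/128$ is decreasing for $\LL\ge5000$ and is less than $75$ at $\LL=5000$. Hence
\[
\frac{|\WW|}{\RR}\le
\begin{cases}
735\Gamma_2+v^{-1}\Gamma_2(45+\LL^{20})&(j=2),\\
735\Gamma_3+v^{-1}\Gamma_3(45+\LL^{14})&(j=3).
\end{cases}
\]
Both quantities are at most $\LL^{29}$ at $v=v_0$.
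\end{proof}

\subsection{Proof of the zero density estimate}\label{final}
Assume \eqref{standing} first. Among the ordinates in $(T/2,T]$ of zeros with $\beta>\s$, choose a maximal set $\WW$ of points at least $1$ apart. For any detector $D$, Proposition \ref{large} gives
\[
\sum_{\gamma\in\WW}|D(\gamma)|=\int_0^\infty\#\{\gamma\in\WW:|D(\gamma)|\ge v\}\,dv\le v_0\big(|\WW|+\LL^{36}\RR\big).
\]
Integrating over the family of Lemma \ref{detect}, we find $0.99|\WW|\le0.75(|\WW|+\LL^{36}\RR)$. So $|\WW|\le4\LL^{36}\RR$, and by Lemma \ref{zeta}(i)
\begin{equation}\label{dyadic}
N(\s,T)-N(\s,T/2)\le4\,T^{\frac94(1-\s)}(\log T)^{37}.
\end{equation}

We now drop \eqref{standing}. There is nothing to prove if $T\le H_0$ or $\s=1$. If $\s\le\frac23$, then $\frac3{2-\s}\le\frac94$ and the theorem follows from \eqref{CS}. For every $\s$,
\[
\frac{3(1-\s)}{2-\s}-\frac94(1-\s)\le\Big(\sqrt3-\frac32\Big)^2<0.054 .
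\]
When $H_0\le T\le e^{5000}$ we have $T\le(\log T)^{588}$ and $47\le(\log T)^{1.2}$. So in this range \eqref{CS} gives
\begin{equation}\label{small}
N(\s,T)\le T^{\frac94(1-\s)}(\log T)^{36}.
\end{equation}
Finally, let $T>e^{5000}$ and $\frac23\le\s<1$. Apply \eqref{dyadic} at $T,T/2,T/4,\dots$ until the height falls below $e^{5000}$, and then apply \eqref{small}. There are fewer than $2\log T$ steps, so
\[
N(\s,T)\le T^{\frac94(1-\s)}\big(8(\log T)^{38}+(\log T)^{36}\big).
\]
This proves Theorem \ref{main}.\qed

\section{Table of comparison}\label{tables}
Table \ref{tab} lists the powers of $T$ in the various estimates, rounded to four places. The column for \cite{GM} is not explicit. Each of the three earlier explicit bounds exceeds $T^\vartheta(\log T)^2$, where $\vartheta$ is the least of their exponents. The last column gives a height from which the bound of Theorem \ref{main} is smaller than this quantity.

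\begin{table}[ht]
\caption{The power of $T$ in bounds for $N(\s,T)$}\label{tab}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\s$&\cite{KLN}&\cite{CPT}&\cite{CS}&\cite{GM}&Theorem \ref{main}&$\log T\ge$\\
\hline
0.68&0.8533&0.8507&0.7273&0.7500&0.7200&58000\\
0.70&0.8000&0.7976&0.6923&0.6923&0.6750&22000\\
0.72&0.7467&0.7444&0.6563&0.6364&0.6300&14000\\
0.75&0.6667&0.6646&0.6000&0.5556&0.5625&9300\\
0.80&0.5333&0.5317&0.5000&0.4286&0.4500&6800\\
0.85&0.4000&0.3988&0.3913&0.3103&0.3375&6200\\
\hline
\end{tabular}
\end{table}

The power $40$ has not been optimized. The exponent $\frac94$ is where our argument stops. Take $\s=\frac23$ and a block $\UU$ of length $T^{3/8}$. Then Lemma \ref{one} for $\UU^2$, Lemma \ref{one} for $\UU^3$, and Proposition \ref{two} for the pair $(\UU^2,\UU)$ all give $T^{3/4}$, up to logarithms. The Density Hypothesis asks for $T^{2/3+\varepsilon}$.

\end{document}
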